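\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U_\lambda}
\newcommand{\W}{\mathcal W_\lambda}
\newcommand{\Cw}{\mathcal C^w}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,d}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\allowdisplaybreaks[2]
\title[The optimal loss in codimension-two restriction]{The optimal loss in codimension-two eigenfunction restriction}
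\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Wang and Zhang showed that the factor $\sqrt{\log\lambda}$ in the $L^2$ restriction estimate for eigenfunctions on submanifolds of codimension two improves to $o(\sqrt{\log\lambda})$ for smooth data and disappears for real-analytic data. We find the optimal factor for every Denjoy--Carleman class, in every dimension. There is no loss precisely when the class is quasianalytic. Otherwise the loss is given by an explicit formula. It is never smaller than $\sqrt{\log\log\lambda}$, which is its order for the non-analytic Gevrey classes. We also remove the loss for every smooth submanifold having finite order of contact with all geodesics, and hence for an open dense set of submanifolds. For spectral clusters, these are exactly the submanifolds for which the log-free bound survives all small perturbations.
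\end{abstract}
\maketitle

\renewcommand{\theequation}{\arabic{equation}}
\section{Introduction}

Throughout, $(M,g)$ is a closed smooth Riemannian manifold of dimension $n\geq3$, $P=\sqrt{-\Delta_g}$, and $\Sigma\subset M$ is a closed embedded smooth submanifold of codimension two. We study the quantity
\[
\Lambda_\Sigma(\lambda)=\frac1{1+\lambda}
\norm{\ind_{[\lambda,\lambda+1)}(P)}_{L^2(M)\to L^2(\Sigma)}^2,\qquad\lambda\geq0.
\]
It controls the restriction of any eigenfunction $e_\lambda$ with $Pe_\lambda=\lambda e_\lambda$, since
\[
\norm{e_\lambda}_{L^2(\Sigma)}\leq(1+\lambda)^{1/2}\Lambda_\Sigma(\lambda)^{1/2}\norm{e_\lambda}_{L^2(M)}.
\]
The restriction theorem of Burq--G\'erard--Tzvetkov \cite{BGT} and Hu \cite{Hu} gives
\begin{equation}\label{bgt}
\Lambda_\Sigma(\lambda)\leq C\log\lambda,\qquad\lambda\geq2,
\end{equation}
and leaves open when one has the log-free estimate
\begin{equation}\label{logfree}
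\sup_{\lambda\geq0}\Lambda_\Sigma(\lambda)<\infty.
\end{equation}
The logarithm was removed by Chen--Sogge \cite{CS} for geodesics when $n=3$. Wang--Zhang \cite{WZ1} removed it for totally geodesic $\Sigma$ in all dimensions, and for curves of finite type when $n=3$.

The closest work to ours is the recent paper \cite{WZ} of Wang and Zhang. For smooth data they prove the bound $A_m+Bm^{-1}\log\lambda$ for every $m\geq2$, with unspecified constants $A_m$, and hence the bound $o(\log\lambda)$. For real-analytic data they prove the log-free estimate. Their examples on $S^3$, and on products with $S^3$, show that no rate in the little-o holds for all smooth $\Sigma$. This leaves two questions. What happens between the analytic and the smooth category? Is a loss typical or exceptional for smooth $\Sigma$? We answer both.

Let $1=w_0\leq w_1\leq\cdots$ be a log-convex sequence and put $W_m=m!\,w_m$. The Denjoy--Carleman class $\Cw$ consists of the smooth functions which locally satisfy $|\partial^\alpha f|\leq C^{|\alpha|+1}W_{|\alpha|}$ for all $\alpha$. It is quasianalytic if and only if $\sum_mW_m/W_{m+1}=\infty$. We call $(M,g,\Sigma)$ \emph{of class $\Cw$} if $M$ is covered by charts in which the coefficients of $g$ belong to $\Cw$ and $\Sigma$ is locally the graph of a $\Cw$ map. Define
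\begin{equation}\label{Omega}
\Omega_w(\lambda)=\inf_{m\geq1}\frac{\log(\lambda W_m)}m,\qquad\lambda\geq2.
\end{equation}
We say that $\Sigma$ has \emph{finite type} if no unit speed geodesic $\gamma$ of $M$ satisfies $\dist(\gamma(u),\Sigma)=O(|u|^j)$, as $u\to0$, for every $j$. Finally, a chart is \emph{adapted} if $\Sigma$ is given in it by the vanishing of the last two coordinates. Cover $\Sigma$ by finitely many adapted charts, each extending past its closure, and let $G_m$ be the maximum of $1$ and the $C^m$ norms of the coefficients of $g$ in these charts.

\begin{mainthm}\label{upper}
Let $(M,g)$ and $\Sigma$ be as above.
\begin{enumerate}
\item[(i)] There is a constant $C$ such that, for all integers $m\geq1$ and all $\lambda\geq2$,
\begin{equation}\label{Cm}
\Lambda_\Sigma(\lambda)\leq C\Big(\log m+\frac{\log(\lambda G_m)}m\Big).
\end{equation}
If $(M,g,\Sigma)$ is of class $\Cw$, then $\Lambda_\Sigma(\lambda)\leq C\,\Omega_w(\lambda)$.
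\item[(ii)] If $(M,g,\Sigma)$ is of class $\Cw$ and $\Cw$ is quasianalytic, then \eqref{logfree} holds.
\item[(iii)] If $\Sigma$ has finite type, then \eqref{logfree} holds. The embeddings of finite type are open and dense in the $C^\infty$ topology.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{lower}
Theorem~\ref{upper} is optimal in the following two senses.
\begin{enumerate}
\item[(i)] Suppose that $(M,g)$ is real analytic and $\Cw$ is not quasianalytic. Then there is a submanifold $\Sigma$ of class $\Cw$ with
\[
0<\limsup_{\lambda\to\infty}\frac{\Lambda_\Sigma(\lambda)}{\Omega_w(\lambda)}<\infty.
\]
\item[(ii)] Suppose that $(M,g)$ is smooth and $\Sigma$ does not have finite type. For every positive function $L(\lambda)=o(\log\lambda)$, every $C^\infty$ neighborhood of $\Sigma$ contains a submanifold $\Sigma'$ with
\[
\limsup_{\lambda\to\infty}\frac{\Lambda_{\Sigma'}(\lambda)}{L(\lambda)}=\infty.
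\]
\end{enumerate}
\end{mainthm}

On the round sphere $S^n$, an interval $[\lambda,\lambda+1)$ contains at most one eigenvalue of $P$. So there Theorem~\ref{lower} is a statement about individual eigenfunctions, for every $n\geq3$.

Since $m!\geq(m/e)^m$, we always have $\Omega_w(\lambda)\geq\log\log\lambda$. Thus \eqref{logfree} holds throughout $\Cw$ if and only if $\Cw$ is quasianalytic, and no class has an optimal growth strictly between $1$ and $\log\log\lambda$. For the Gevrey classes $W_m=(m!)^s$, $s>1$, the optimal estimate is
\[
\norm{e_\lambda}_{L^2(\Sigma)}\leq C\lambda^{1/2}\sqrt{\log\log\lambda}\,\norm{e_\lambda}_{L^2(M)},\qquad\lambda\geq3.
\]
For $w_m=\exp(m^a)$, $a>1$, the function $\Omega_w$ has order $(\log\lambda)^{1-1/a}$. The theorems also show that the interior of the set of smooth embeddings satisfying \eqref{logfree} is exactly the set of embeddings of finite type. We do not classify the individual smooth submanifolds of infinite type that satisfy \eqref{logfree}, and our lower bounds, like those of \cite{WZ}, hold along a sequence of frequencies.

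Zhang--Zhu \cite{ZZ} determined the optimal growth of the scalar Stein--Wainger integral $\operatorname{p.v.}\int_{-1}^1e^{i\lambda\psi(t)}\dd t/t$ in each Denjoy--Carleman class, and found that boundedness is equivalent to quasianalyticity. Their theorem suggested the form of ours, but the rates are not the same. When $w_m$ behaves like $(\log m)^{sm}$ with $s>1$, their rate is $\log\log\log\lambda$, whereas $\Omega_w$ has order $\log\log\lambda$. The term $\log m$ in \eqref{Cm} is an analogue of Parissis' bound \cite{Par} for polynomial phases.

\subsection*{Proof outline}
Section~\ref{sec:upper} starts from the reduction in \cite{WZ}, which uses Tataru's phase-space representation \cite{Tat}, to a singular Radon transform. In \cite{WZ} this operator is estimated by a theorem of Stein--Street \cite{SS}, which supplies no explicit dependence on $m$. We estimate it directly. The new observation is that the operator differs from transport along the geodesic flow of $\Sigma$ by a \emph{nonnegative} Hamiltonian, whose gradient is bounded by its square root. This lets us argue on one geodesic of $\Sigma$ at a time, much as Ricci--Stein \cite{RS} do for oscillatory kernels on the line. The norm is then controlled by the logarithmic measure of a set of degenerate chords (Proposition~\ref{criterion}). Polynomial approximation bounds this measure in general. It is $O(1)$ under a finite generation condition, which in the quasianalytic case follows from the resolution of singularities of Bierstone--Milman \cite{BM}.

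Section~\ref{sec:lower} proves Theorem~\ref{lower}. As in \cite{WZ}, the source of growth is the counterexample of Montgomery-Smith and Carbery--Hofmann \cite{MS} to the endpoint Strichartz estimate in the plane, and we use the lacunary profiles of \cite{WZ}. We transplant the planar solution to a tube around an arbitrary geodesic, so that no exact spectral projector is needed.

\subsection*{Notation}
The letters $C,c$ denote positive constants which may depend on $(M,g,\Sigma)$ and the charts, but never on $\lambda$ or $m$. We write $A\approx B$ if $cB\leq A\leq CB$. The logarithmic measure of a set of points $s$, relative to $t$, is its measure for $ds/|t-s|$. We use Markov's inequality $\max_{[-r,r]}|p'|\leq d^2r^{-1}\max_{[-r,r]}|p|$ for polynomials of degree at most $d$. When $n=3$ the variables $z,\zeta,\xi$ below are absent.

\renewcommand{\theequation}{\thesection.\arabic{equation}}
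\section{Proof of Theorem 1}\label{sec:upper}

Since $\Lambda_\Sigma$ is locally bounded, we may assume that $\lambda$ is large.

\subsection{Chords}

Work in an adapted chart $(t,z,y)\in\R\times\R^{n-3}\times\R^2$. We consider geodesics of $M$ along which $t$ increases, and parametrize them by $t$. The unit covector $(\tau,\zeta,\eta)$ of such a geodesic satisfies $\tau=H(t,z,y,\zeta,\eta)$, where $H$ is smooth with negative definite Hessian in $(\zeta,\eta)$, and
\[
\dot z=-H_\zeta,\qquad\dot y=-H_\eta,\qquad\dot\zeta=H_z,\qquad\dot\eta=H_y.
\]
Put $\xi=(z,\zeta)$ and use $v=\dot y$ as a coordinate in place of $\eta$. We call $(\xi,y,v)$ the \emph{state} of the geodesic. It solves a smooth system
\begin{equation}\label{ode}
\dot\xi=\mathcal X(t,\xi,y,v),\qquad\dot y=v,\qquad\dot v=\mathcal F(t,\xi,y,v).
\end{equation}
The states with $y=v=0$ identify the points $\rho=(t,\xi)$ with unit tangent vectors of $\Sigma$. Let $\tau_0(\rho)$ be the corresponding value of $\tau$. Because $H_\eta=0$ at $v=0$, we have
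\begin{equation}\label{quad0}
\tau_0-\tau=\langle Q_0(t,\xi,v)v,v\rangle\qquad\text{when }y=0,
\end{equation}
with $Q_0$ smooth and positive definite. For the same reason,
\[
\T:=\partial_t+\mathcal X(t,\xi,0,0)\cdot\partial_\xi=\partial_t+X_{\tau_0},
\qquad\text{where}\quad X_f=-f_\zeta\cdot\partial_z+f_z\cdot\partial_\zeta.
\]
This field generates the geodesic flow of $\Sigma$, and its flow preserves $d\xi$. From now on $\rho$ stays in a compact set, and $h:=|t-s|$ and all radii $r$ are small in terms of that set.

Let $Y(t,s,\xi,v)$ be the $y$-coordinate at time $s$ of the geodesic with state $(\xi,0,v)$ at time $t$. The quotient $Y/(s-t)$ is smooth and equals $v$ at $s=t$. Hence there is a unique small $v=v(t,s,\xi)$, smooth in all variables, for which this quotient vanishes. The resulting geodesic meets $\Sigma$ at the times $t$ and $s$, and we call it the \emph{chord} $(t,s,\xi)$. Denote by $\kappa(t,s,\xi)=(z_*,\zeta_*)$ its $\xi$-coordinate at time $s$, by $S(t,s,\xi)$ its length multiplied by $\sgn(t-s)$, and by $\tau(t,s,\xi)$ its $\tau$-coordinate at time $t$. For fixed $s$, the first variation formula reads
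\begin{equation}\label{dS}
dS=\tau\dd t+\zeta\cdot dz-\zeta_*\cdot dz_*.
\end{equation}
In particular $\xi\mapsto\kappa(t,s,\xi)$ is symplectic, so it preserves $d\xi$. Its inverse is $\kappa(s,t,\cdot)$. Set
\[
E(t,s,\xi)=\tau_0(t,\xi)-\tau(t,s,\xi),\qquad
y_\rho(s)=Y(t,s,\xi,0),\qquad
\vartheta(t,s,\xi)=\frac{y_\rho(s)}{s-t}.
\]
Thus $y_\rho$ records how the geodesic of $M$ tangent to $\rho$ leaves $\Sigma$, and $y_\rho(t)=\dot y_\rho(t)=0$. The fundamental theorem of calculus in $v$ gives $\vartheta=-\mathcal Mv(t,s,\xi)$ with a smooth matrix $\mathcal M=I+O(h)$. By \eqref{quad0},
\begin{equation}\label{quad}
E=\langle Q(t,s,\xi)\vartheta,\vartheta\rangle,\qquad Q\text{ smooth and positive definite}.
\end{equation}
We measure the size of $y_\rho$ by
\[
a_\rho(r)=\max_{|s-t|\leq r}|\ddot y_\rho(s)|,\qquad A_\rho(r)=\lambda r^3a_\rho(r)^2.
\]
Note that $A_\rho(r)\leq C\lambda r^3$ and that $A_\rho(r)/r^3$ is nondecreasing. Consequently, for fixed $b\geq1$ and $\epsilon>0$,
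\begin{equation}\label{geom}
\int\ind_{\{A_\rho(br)\geq1\}}\min\{1,A_\rho(r)^{-\epsilon}\}\frac{dr}r\leq C_{b,\epsilon},
\end{equation}
and the same bound holds for the sum over dyadic $r$.

\begin{lemma}[Derivative bounds]\label{deriv}
With $a=a_\rho(h)$,
\[
0\leq E\leq Ch^2a^2,\qquad|E_s|\leq Cha^2,\qquad
|E_{ss}|+|\T E_s|\leq Ca^2,\qquad|\nabla_\xi E|\leq Ch^2a.
\]
\end{lemma}

\begin{proof}
Taylor's formula gives $|\partial_s^jy_\rho(s)|\leq h^{2-j}a$ for $j\leq2$. The position of a geodesic at time $s$ is annihilated by the vector field of \eqref{ode}. At $y=v=0$ this says
\[
\T y_\rho(s)=-\partial_vY(t,s,\xi,0)\,\ddot y_\rho(t).
\]
Since $\partial_vY=O(h)$, we get $|\T y_\rho|\leq Cha$ and $|\T\partial_sy_\rho|\leq Ca$. Therefore
\[
|\vartheta|\leq ha,\qquad|\vartheta_s|+|\T\vartheta|\leq Ca,\qquad|\vartheta_{ss}|+|\T\vartheta_s|\leq Ca/h.
\]
Also $\nabla_\xi\vartheta=O(h)$, because $\vartheta$ is smooth and vanishes at $s=t$. Now differentiate \eqref{quad} and use $a\leq C$.
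\end{proof}

\begin{lemma}[Change of base point]\label{compare}
Let $\rho=(t,\xi)$ and $\rho'=(s,\xi')$ with $h\leq r$. If $\rho,\rho'$ lie on one trajectory of $\T$, or if $\xi'=\kappa(t,s,\xi)$, then
\begin{equation}\label{comp}
A_{\rho'}(r)\leq A_\rho(2r),\qquad A_\rho(r)\leq A_{\rho'}(2r).
\end{equation}
In the second case $|E_s(t,s,\xi)|=|E_s(s,t,\xi')|$, where $E_s$ always denotes the derivative in the second argument.
\end{lemma}

\begin{proof}
Put $a=a_\rho(2r)$. Between the times $t$ and $s$, the geodesic tangent to $\rho$ has $|y|+|v|\leq Cra$. We claim that its state at time $s$ is within $Cra$ of $(\xi',0,0)$. In the first case this is Gronwall's inequality for the first equation of \eqref{ode}. In the second case the chord starts with $|v(t,s,\xi)|\leq Cra$, so its state $(\xi',0,v')$ at time $s$ is within $Cra$ of that of the tangent geodesic. Then $|v'|\leq Cra$, and the claim follows. Lipschitz dependence on initial data now gives $|\ddot y_{\rho'}-\ddot y_\rho|\leq Cra\leq a$ on $[s-r,s+r]$. Thus $a_{\rho'}(r)\leq2a$, which implies the first inequality in \eqref{comp}. Both relations are symmetric, so the second holds too.

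Let $D(t,z;s,z_*)=\sgn(t-s)\,d_g((t,z,0),(s,z_*,0))$. Along a chord, $\tau=D_t$ and $\zeta=D_z$. Differentiating the last identity in $\zeta$ shows that $D_{zz_*}$ is invertible. Differentiating both in $s$ gives
\[
|E_s|=|D_{ts}-D_{tz_*}D_{zz_*}^{-1}D_{zs}|
=\frac{|\det\partial_{(t,z)}\partial_{(s,z_*)}D|}{|\det D_{zz_*}|}.
\]
The right side does not change when the two endpoints are exchanged.
\end{proof}

\subsection{The phase-space reduction}

Let $\W$ be the Bargmann transform in $z$,
\[
\W f(t,\xi)=c_\lambda\int_{\R^{n-3}}e^{-\lambda|z'-z|^2/2-i\lambda\zeta\cdot(z'-z)}f(t,z')\dd z',
\]
normalized to be an $L^2$ isometry. For a smooth function $F(t,\xi)$ put
\[
F^\sharp=|F|+\lambda^{-1/2}\big(|(\partial_z-i\lambda\zeta)F|+|\partial_\zeta F|\big).
\]
One has $(\partial_z-i\lambda\zeta)\W f=i\partial_\zeta\W f$ and $\norm{\partial_{\zeta_j}\W f}_2^2=\frac\lambda2\norm f_2^2$, see the proof of \cite[Lemma~2.8]{WZ}. Hence
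\begin{equation}\label{sharp}
\norm{(\W f)^\sharp}_2\leq C\norm f_2.
\end{equation}
For a small fixed $r_0$ define
\[
\U F(t,\xi)=\int_{\lambda^{-1}\leq|t-s|\leq r_0}e^{i\lambda S(t,s,\xi)}F(s,\kappa(t,s,\xi))\frac{ds}{t-s}.
\]
The following reduction is all that we take from \cite{WZ} for the upper bounds.

\begin{proposition}[Wang--Zhang]\label{reduction}
There are finitely many coordinate systems, obtained from the fixed adapted charts by orthogonal changes of the first $n-2$ variables, and in each of them a compact set $K$ of unit tangent vectors $\rho$, such that
\[
\Lambda_\Sigma(\lambda)\leq C+C\max_K\ \sup_{f\in C_c^\infty,\ \norm f_2=1}\norm{\U\W f}_{L^2(K)}.
\]
\end{proposition}

\begin{proof}
We explain how to read this from \cite{WZ}. The cluster projector is dominated by a smooth projector $\varrho(\lambda-P)$, with $|\varrho|\geq1/2$ on $[-1,1]$ and $\widehat\varrho$ of small support. By \cite[Proposition~2.1]{WZ}, the localized $TT^*$ operator of its restriction is a finite sum of terms $-i\lambda(H^+_\lambda-H_\lambda^-)$, up to an error of norm $O(\lambda)$. By the formulas in the proof of \cite[Lemma~2.3]{WZ}, $H_\lambda^-$ is the complex conjugate of an operator of the same form as $H_\lambda^+$. The phase $\Phi_+$ of $H_\lambda^+$ is the partial Legendre transform in $z_*$ of the function $D$ above. So the map and the phase attached to $\Phi_+$ in \cite[Lemma~2.9]{WZ} are our $\kappa$ and $S$. That lemma gives, up to an operator of norm $O(1)$,
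\[
H_\lambda^+f(t,\cdot)=\W^*\int k_\lambda(t-s)\,b(t,s,\xi)\,e^{i\lambda S}(\W f)(s,\kappa)\dd s.
\]
Here $b\in C_c^\infty$ is fixed and $k_\lambda(r)$ is $1/r$ smoothly truncated to $C/\lambda\leq|r|\leq c$. Since $\kappa$ preserves measure, Minkowski's inequality lets us make the truncation sharp and replace $b(t,s,\xi)$ by $b(t,t,\xi)$, with error $O(1)$. Take $K=\operatorname{supp}b(t,t,\xi)$.
\end{proof}

\begin{lemma}[Transport equation]\label{transport}
Let $u=e^{i\lambda S}F(s,\kappa)$ and $u^\sharp=F^\sharp(s,\kappa)$. There is a real smooth function $\ell_0(\rho)$, independent of $s$, such that
\[
|\T u-i\lambda(\ell_0-E)u|\leq C\big(hA_\rho(h)\big)^{1/2}u^\sharp.
\]
\end{lemma}

\begin{proof}
Fix $s$. By \eqref{dS},
\[
\T u=i\lambda(\tau+\zeta\cdot\T z)u
+e^{i\lambda S}\big[(F_z-i\lambda\zeta_*F)\cdot\T z_*+F_\zeta\cdot\T\zeta_*\big].
\]
The first term is $i\lambda(\ell_0-E)u$ with $\ell_0=\tau_0+\zeta\cdot\T z$. The second is at most $\lambda^{1/2}|\T\kappa|u^\sharp$. Differentiating \eqref{dS} gives $d\tau\wedge dt+d\zeta\wedge dz=d\zeta_*\wedge dz_*$. The field $\partial_t+X_\tau$ lies in the kernel of the left side, so it annihilates $\kappa$. Thus $\T\kappa=X_E\kappa$, and Lemma~\ref{deriv} gives $\lambda^{1/2}|\T\kappa|\leq C\lambda^{1/2}h^2a_\rho(h)=C(hA_\rho(h))^{1/2}$.
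\end{proof}

\subsection{Degenerate chords}

Fix a small compact neighborhood $K'$ of $K$. For $b\geq1$, let $\D_b$ be the set of chords $(t,s,\xi)$ with
\begin{equation}\label{degenerate}
A_\rho(bh)\geq1\qquad\text{and}\qquad\lambda h^2|E_s(t,s,\xi)|\leq A_\rho(bh)^{9/10}.
\end{equation}
These sets increase with $b$. Put
\[
\mathfrak m_b(\delta)=\sup_{(t,\xi)\in K'}\int_{|t-s|\leq\delta}\ind_{\D_b}(t,s,\xi)\frac{ds}{|t-s|}.
\]

\begin{proposition}\label{criterion}
There are constants $b$, $\delta_0$ and $C$ such that, for $0<\delta\leq\delta_0$ and all large $\lambda$,
\[
\norm{\U F}_{L^2(K)}\leq C\Big(\log\frac1\delta+\mathfrak m_b(\delta)\Big)\norm{F^\sharp}_2.
\]
Consequently $\Lambda_\Sigma(\lambda)\leq C\max_K\big(\log(1/\delta)+\mathfrak m_b(\delta)\big)$.
\end{proposition}

\begin{proof}
The last assertion follows from the first by Proposition~\ref{reduction} and \eqref{sharp}. By Minkowski's inequality, any set of chords with $h\geq\delta/8$ contributes at most $C\log(1/\delta)\norm F_2$. For the rest we may restrict $t$ to an interval $I_0$ of length $\delta$ and $s$ to $I^*=5I_0$, since the intervals $I^*$ have bounded overlap.

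Fix a trajectory of $\T$ meeting $K\cap\{t\in I_0\}$. For $t\in I^*$ it stays well inside $K'$ if $\delta_0$ is small. Along it we write $A_t(r)$, $E(t,s)$, $u(t,s)$ and $u^\sharp(t,s)$, so that $\T$ becomes $\partial_t$. Multiplying $u$ by the factor $\exp(-i\lambda\int^t\ell_0)$, which does not depend on $s$, we obtain from Lemma~\ref{transport}
\begin{equation}\label{fibre}
|\partial_tu+i\lambda Eu|\leq C\big(hA_t(h)\big)^{1/2}u^\sharp,\qquad|u|\leq u^\sharp.
\end{equation}
We must estimate $\int u(t,s)\dd s/(t-s)$ in $L^2(I_0)$, and then integrate the square over the trajectories. For each fixed $t$, this last integration is with respect to $d\xi$.

\emph{The decomposition.}
Tile $\{t\neq s\}$ by the Whitney squares $\mathsf R=I\times J$, where $I,J$ are nonadjacent dyadic intervals of equal length $r$ with adjacent parents. On $\mathsf R$ we have $r\leq h\leq4r$, and each $I$ occurs in three squares. We use only the squares with $r\leq\delta/4$ and $I\cap I_0\neq\emptyset$. They cover the points with $t\in I_0$ and $0<h\leq\delta/8$. Let $A_{\mathsf R}=\sup_{t\in I}A_t(8r)$. By \eqref{comp},
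\begin{equation}\label{AR}
A_t(2h)\leq A_{\mathsf R}\leq A_t(16h)\qquad\text{on }\mathsf R.
\end{equation}
Suppose that $A=A_{\mathsf R}>1$. Then $r\geq c\lambda^{-1/3}$, so the truncation at $h=\lambda^{-1}$ does not affect $\mathsf R$. Lemma~\ref{deriv} gives
\begin{equation}\label{grad}
\lambda|\nabla_{t,s}E_s|\leq CAr^{-3}\qquad\text{on }\mathsf R.
\end{equation}
Divide $\mathsf R$ into equal small squares of side $l\approx rA^{-1/5}$, so small that $\lambda r^2E_s$ varies by at most $\frac12A^{9/10}$ on each. Call a small square \emph{good} if $\lambda r^2|E_s|\geq A^{9/10}$ at one of its points. Define the \emph{near region} by $h\leq\delta/8$ and $A_t(16h)\leq1$. By \eqref{AR} it is disjoint from the good squares.

Consider a remaining point with $h\leq\delta/8$. It has $A_t(16h)>1$. If it lies in a square with $A_{\mathsf R}\leq1$, then $\lambda h^2|E_s|\leq C$ by Lemma~\ref{deriv}. Otherwise it lies in a small square which is not good, and $\lambda h^2|E_s|\leq16A_t(16h)^{9/10}$. Since $A_t(r)/r^3$ is nondecreasing, in both cases the chord belongs to $\D_{b/2}$ for a large fixed $b$.

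\emph{The near region.}
For given $t$, this region has the form $h\leq r(t)$, and there $A_t(2h)\leq(h/r(t))^3$. For $t'$ between $s$ and $t$ we have $A_{t'}(h)\leq A_t(2h)$ by \eqref{comp}, and so $\lambda E(t',s)\leq Ch^{-1}(h/r(t))^3$. Put $f_0(s)=u(s,s)$, whose modulus is that of $F$ on the trajectory. Solving \eqref{fibre} with an integrating factor and using Cauchy--Schwarz, we get
\[
|u(t,s)-f_0(s)|\leq C\Big(\frac h{r(t)}\Big)^3|f_0(s)|
+Ch\Big(\int_{I^*}u^\sharp(t',s)^2\dd t'\Big)^{1/2}.
\]
Hence the near contribution is bounded by a constant times the sum of the maximal truncated Hilbert transform of $\ind_{I^*}f_0$, its Hardy--Littlewood maximal function, and $\norm{u^\sharp}_{L^2(I^*\times I^*)}$. Its squared norm in $L^2(I_0)$ is therefore at most
\[
C\int_{I^*}|f_0|^2\dd s+C\iint_{I^*\times I^*}(u^\sharp)^2\dd t\dd s.
\]
The integral of this over the trajectories is at most $C\norm{F^\sharp}_2^2$, because $\kappa$ preserves measure.

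\emph{The good squares.}
Let $I'\times J'\subset\mathsf R$ be good and let $s,s'\in J'$. Define, for $t\in I'$,
\[
\Pi=\frac{u(t,s)\overline{u(t,s')}}{(t-s)(t-s')},\qquad
\Pi^\sharp=\frac{u^\sharp(t,s)u^\sharp(t,s')}{r^2},\qquad
\omega=\lambda\big(E(t,s)-E(t,s')\big).
\]
On $I'\times J'$ the function $E_s$ has constant sign. Together with \eqref{grad} this gives
\[
|\omega|\geq\omega_0:=\tfrac12A^{9/10}r^{-2}|s-s'|,\qquad|\omega'|\leq C\omega_0/l.
\]
If $\phi'=\omega$, one integration by parts shows that the integral of $e^{-i\phi}$ over any subinterval of $I'$ is $O(\omega_0^{-1})$. By \eqref{fibre}, the function $\widetilde\Pi=e^{i\phi}\Pi$ satisfies $|\widetilde\Pi|\leq\Pi^\sharp$ and $|\widetilde\Pi'|\leq CA^{1/2}r^{-1}\Pi^\sharp$. Since $l^{-1}\leq CA^{1/2}r^{-1}$,
\[
\Big|\int_{I'}\Pi\dd t\Big|
\leq\frac C{\omega_0}\int_{I'}\big(l^{-1}|\widetilde\Pi|+|\widetilde\Pi'|\big)\dd t
\leq CA^{-1/5}\frac l{|s-s'|}\int_{I'}\Pi^\sharp\dd t.
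\]
Take the geometric mean with the trivial bound $\int_{I'}\Pi^\sharp\dd t$, and integrate in $s,s'$. Schur's test for the kernel $(l/|s-s'|)^{1/2}$ on $J'$ yields
\[
\int_{I'}\Big|\int_{J'}\frac{u(t,s)}{t-s}\dd s\Big|^2dt
\leq CA^{-1/10}\frac l{r^2}\iint_{I'\times J'}(u^\sharp)^2\dd t\dd s.
\]
Let $g_{\mathsf R}(t)$ be the total contribution of the good squares in $\mathsf R$. Each row of $\mathsf R$ has $r/l$ small squares, so
\[
\int_I|g_{\mathsf R}|^2\dd t\leq CA_{\mathsf R}^{-1/10}\iint_{\mathsf R}(u^\sharp)^2\frac{dt\dd s}h.
\]
For fixed $t$, the sum of $A_{\mathsf R}^{-1/20}$ over the squares with $t\in I$ and $A_{\mathsf R}>1$ is bounded, by \eqref{AR} and \eqref{geom}. Cauchy--Schwarz now gives
\begin{equation}\label{good}
\int_{I_0}\Big|\sum_{\mathsf R}g_{\mathsf R}\Big|^2dt
\leq C\sum_{A_{\mathsf R}>1}A_{\mathsf R}^{-1/20}\iint_{\mathsf R}(u^\sharp)^2\frac{dt\dd s}h.
\end{equation}
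Let $\rho'=(s,\kappa(t,s,\xi))$ be the other end of the chord. By \eqref{comp} and \eqref{AR}, $A_{\rho'}(h)\leq A_{\mathsf R}\leq A_{\rho'}(32h)$. So we may integrate \eqref{good} over the trajectories and change variables from $\xi$ to $\kappa$, obtaining at most
\[
C\int F^\sharp(\rho')^2\int\ind_{\{A_{\rho'}(32h)\geq1\}}\min\{1,A_{\rho'}(h)^{-1/20}\}\frac{dt}h\dd\rho'
\leq C\norm{F^\sharp}_2^2.
\]

\emph{The degenerate chords.}
By Lemma~\ref{compare}, $(t,s,\xi)\in\D_{b/2}$ implies $(s,t,\kappa(t,s,\xi))\in\D_b$. Cauchy--Schwarz in $s$, followed by the same change of variables, gives
\[
\int_K\Big(\int_{h\leq\delta}\ind_{\D_{b/2}}|F(s,\kappa)|\frac{ds}h\Big)^2dt\dd\xi
\leq\mathfrak m_b(\delta)^2\norm F_2^2.
\]
Adding the contributions completes the proof.
\end{proof}

\subsection{Polynomial approximation}

The next lemma is a minimum modulus estimate of classical type. It is related to the logarithmic measure lemma of Papadimitrakis--Parissis \cite{PP}.

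\begin{lemma}\label{polynomial}
Let $Z$ be a polynomial of degree at most $d$, where $d\geq2$, with $Z(0)=0$. Write $Z^*(r)=\max_{[-r,r]}|Z|$ and suppose that $Z^*(R)\leq e^d$. For $b\geq1$ and $0<\theta<1$, the set
\[
\{s:\ b|s|\leq R,\quad Z^*(b|s|)\geq e,\quad|Z(s)|\leq Z^*(b|s|)^\theta\}
\]
has logarithmic measure at most $C_{b,\theta}\log d$, relative to $0$.
\end{lemma}

\begin{proof}
We may assume that the set is nonempty. Write $Z(s)=c_0\prod_j(s-z_j)$ and
\[
V(r)=\log|c_0|+\sum_j\log(br+|z_j|)\geq\log Z^*(br).
\]
Then $V$ increases from $-\infty$ to $\infty$, and $rV'(r)$ is nondecreasing. For $x\geq0$,
\[
\int_\beta^{2\beta}\log\frac{br+x}{|r-x|}\frac{dr}r\leq C_b\frac\beta{\beta+x},
\]
as one sees by treating $x\leq4\beta$ and $x>4\beta$ separately. Summing over $x=|z_j|$ gives
\[
\int_\beta^{2\beta}\big(V(r)-\log|Z(\pm r)|\big)\frac{dr}r\leq C\beta V'(\beta)\leq C\big(V(2\beta)-V(\beta)\big).
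\]
The integrand is nonnegative. On the set in question, $V(|s|)\geq1$ and the integrand is at least $(1-\theta)V(|s|)$. So if $V(\beta)\geq1$, the part of the set in $\beta\leq|s|\leq2\beta$ has logarithmic measure at most
\[
C\min\Big\{1,\frac{V(2\beta)-V(\beta)}{V(\beta)}\Big\}\leq C\log\frac{V(2\beta)}{V(\beta)}.
\]
Let $V(\beta_0)=1$ and sum over $\beta=2^j\beta_0\leq R/b$, $j\geq0$. The sum telescopes and is at most $C\log V(2R/b)$. Jensen's formula, and Markov's inequality applied to the Taylor coefficients of $Z$, give
\[
V(2R/b)\leq d\log3+\log\max_{|z|=R}|Z(z)|\leq d\log3+d^2+d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}(i)]
By \eqref{bgt} we may assume that $m\geq6$. With small constants $c,c_1$, set
\[
\varepsilon=c(\lambda^{10}G_m)^{-2/m},\qquad\delta_1=c_1\varepsilon m^{-2},\qquad\delta=\delta_1/b.
\]
Then $\log(1/\delta)$ is bounded by the right side of \eqref{Cm}. So is $\log\log\lambda$, because $\log m+m^{-1}\log\lambda\geq1+\log\log\lambda$. If $\delta_1<\lambda^{-1}$, then \eqref{bgt} already gives \eqref{Cm}. By Proposition~\ref{criterion}, it remains to prove that
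\begin{equation}\label{loglog}
\mathfrak m_b(\delta)\leq C\log\log\lambda\qquad\text{when }\delta_1\geq\lambda^{-1}.
\end{equation}

Fix $\rho\in K'$ and translate its base point to the origin. Let $\widetilde g$ be the Taylor polynomial of $g$ of degree $m-1$. On the cube $[-\varepsilon,\varepsilon]^n$,
\[
\norm{g-\widetilde g}_{C^3}\leq C^mG_m\varepsilon^{m-3}\leq G_m(C^2\varepsilon)^{m/2}\leq\lambda^{-10}.
\]
In particular $\widetilde g$ is bounded there, and Markov's inequality gives $|\partial^\alpha\widetilde g(0)|\leq C(m^2/\varepsilon)^{|\alpha|}$. Hence on a fixed large ball in $\mathbb C^n$ the rescaled metric $\widetilde g(\delta_1\,\cdot)$ is within $Cc_1$ of the constant metric $g(0)$.

The functions $\sigma\mapsto\delta_1^{-1}y_\rho(\delta_1\sigma)$ and $\sigma\mapsto E(0,\delta_1\sigma,\xi)$ are obtained from the metric $g(\delta_1\,\cdot)$ by solving \eqref{ode} and applying the implicit function theorem. For the constant metric both functions vanish. If $c_1$ is small, the same construction for $\widetilde g(\delta_1\,\cdot)$ produces bounded holomorphic functions on $|\sigma|<4$, uniformly in $\rho\in K'$ and $m$. By Lipschitz dependence on the coefficients, these approximate the true functions to within $C\lambda^{-10}$ on $[-1,1]$, in $C^2$ and $C^1$ respectively. Truncate their Taylor series and undo the scaling. We obtain an integer $d\approx\log\lambda$ and real polynomials $p$ (with values in $\R^2$) and $q$, of degree less than $d$, such that
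\begin{equation}\label{approx}
|y_\rho-p|+|\ddot y_\rho-\ddot p|+|E_s(0,s,\xi)-q'(s)|\leq C\lambda^{-9},\qquad|s|\leq\delta_1.
\end{equation}

Put $Z(s)=\lambda s^2q'(s)$. Enlarging $d$ by a constant factor, we have $Z^*(\delta_1)\leq C\lambda\leq e^d$. Let $\lambda^{-1}\leq r\leq\delta_1$, and take all maxima over $[-r,r]$. Markov's inequality, \eqref{approx} and \eqref{quad} give
\[
r^4a_\rho(r)^2\leq Cd^8\big(\max|y_\rho|^2+\lambda^{-18}\big),\qquad
\max|y_\rho|^2\leq Cr^2\max E\leq Cr^3\max|E_s|.
\]
Since $\lambda q'(s)=\int_0^1(1-u)Z''(us)\dd u$, we also have $\lambda r^2\max|q'|\leq d^4Z^*(r)$. Therefore
\begin{equation}\label{AZ}
A_\rho(r)\leq Cd^{12}\big(1+Z^*(r)\big).
\end{equation}

Now let $(0,s,\xi)\in\D_b$ with $|s|\leq\delta$, and put $A=A_\rho(b|s|)$. The points with $1\leq A\leq d^{1000}$ have logarithmic measure $O(\log d)$, since $A_\rho(r)/r^3$ is nondecreasing. At the other points $b|s|\geq\lambda^{-1}$, and for large $\lambda$ the bounds \eqref{AZ}, \eqref{degenerate} and \eqref{approx} imply
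\[
Z^*(b|s|)\geq A^{0.98}\geq e,\qquad|Z(s)|\leq A^{0.9}+1\leq Z^*(b|s|)^{0.95}.
\]
By Lemma~\ref{polynomial} these points also have logarithmic measure $O(\log d)$. This proves \eqref{loglog}, and hence \eqref{Cm}.

Suppose that $(M,g,\Sigma)$ is of class $\Cw$. The class is closed under composition \cite[Theorem~4.7]{BM}, and flattening the graph $\Sigma$ costs one derivative in $g$. So in suitable adapted charts $G_m\leq C^{m+1}W_{m+1}$. As $\log m\leq1+m^{-1}\log m!$, the estimate \eqref{Cm} gives $\Lambda_\Sigma(\lambda)\leq Ck^{-1}\log(\lambda W_k)$ for all $k=m+1\geq2$. The case $k=1$ is \eqref{bgt}. Take the infimum over $k$.
\end{proof}

\subsection{Finite generation}

Let $\G$ be the generator of the geodesic flow on $TM$. In an adapted chart, regard $y$ as an $\R^2$-valued function on $TM$. The following condition is a pointwise analogue of the finite generation hypotheses in \cite{SS}.

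\begin{proposition}\label{FG}
Suppose that each unit vector tangent to $\Sigma$ has a neighborhood in $TM$ on which
\begin{equation}\label{fg}
|\G^{d+1}y|\leq C\sum_{j=0}^d|\G^jy|
\end{equation}
for some $d\geq2$ and $C$. Then \eqref{logfree} holds.
\end{proposition}

\begin{proof}
By Leibniz' rule, \eqref{fg} is unaffected by a change of the defining function $y$, or by multiplying $\G$ by a positive smooth function. So it holds for derivatives in the parameter $t$. Cover $K'$ by finitely many of the neighborhoods, and fix $\delta$ so small that for each $\rho\in K'$ the tangent geodesic stays in one of them for $|s-t|\leq2b\delta$. We show that $\mathfrak m_b(\delta)\leq C$.

Take $t=0$ and let $\alpha=\sum_{j\leq d}|y_\rho^{(j)}(0)|$. Gronwall's inequality gives $|y_\rho^{(d+1)}|\leq C\alpha$. If $\alpha=0$, then $A_\rho=0$ and there are no degenerate chords. Otherwise let $p$ be the Taylor polynomial of $y_\rho$ of degree $d$. For $r\leq\delta$, equivalence of norms on polynomials gives
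\[
p^*:=\max_{[-r,r]}|p|\approx\sum_{j\leq d}|p^{(j)}(0)|r^j\geq\alpha r^d.
\]
Hence on $[-2br,2br]$, for $j\leq2$,
\[
|p^{(j)}|\leq Cr^{-j}p^*,\qquad|(y_\rho-p)^{(j)}|\leq Cr^{1-j}p^*.
\]
It follows that $A_\rho(2br)\leq C\widetilde A$, where $\widetilde A=\lambda(p^*)^2/r$. The function $q(s)=s^{-2}\langle Q(0,0,\xi)p(s),p(s)\rangle$ is a polynomial of degree at most $2d$ with $q(0)=0$. By \eqref{quad},
\[
\max_{[-r,r]}|q'|\geq c(p^*)^2r^{-3},\qquad
|E_s-q'|\leq C(p^*)^2r^{-2}\quad\text{for }r\leq|s|\leq2r.
\]
A chord in $\D_b$ with $r\leq|s|\leq2r$ has $A_\rho(2br)\geq1$ and $\lambda r^2|E_s|\leq C\widetilde A^{9/10}$. It therefore satisfies
\[
|q'(s)|\leq C\big(A_\rho(2br)^{-1/10}+r\big)\max_{[-r,r]}|q'|.
\]
By Remez' inequality, such $s$ form a set of logarithmic measure at most $C(A_\rho(2br)^{-1/10}+r)^{1/(2d)}$. The sum over dyadic $r$ with $A_\rho(2br)\geq1$ is bounded by \eqref{geom}. Now apply Proposition~\ref{criterion}.
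\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}(ii)]
Let $\mathcal C$ be the union of the classes defined by the shifted sequences $(w_{m+i})_m$, $i\geq0$. It is quasianalytic and satisfies the axioms of \cite[Section~3]{BM}, see \cite[(4.1)]{BM}. In an adapted chart obtained by flattening $\Sigma$, the components of all $\G^jy$ belong to $\mathcal C$. We use the following case of \cite[Theorem~5.9]{BM}. If $f\in\mathcal C$ has a nonzero Taylor series at a point, there is a proper surjective $\mathcal C$-map $\pi$ from a manifold onto a neighborhood of that point, such that $f\circ\pi$ is locally a monomial in suitable coordinates times a nonvanishing function.

Fix a unit vector $\mathbf e$ tangent to $\Sigma$. The ring of formal power series at $\mathbf e$ is Noetherian. So there is $d\geq2$ such that the Taylor series of each component $f_0$ of $\G^{d+1}y$ lies in the ideal generated by those of the components $f_1,\ldots,f_k$ of $y,\G y,\ldots,\G^dy$. A function with zero Taylor series vanishes near $\mathbf e$ and can be discarded. Apply the quoted theorem to $f=f_0f_1\cdots f_k$, and consider a point of $\pi^{-1}(\mathbf e)$.

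Near this point each factor has the form $f_i\circ\pi=x^{\alpha_i}u_i$ with $u_i$ smooth and nonvanishing. Indeed, this is true for the Taylor series by unique factorization, and quasianalyticity then allows division by the coordinates. The formal relation at $\mathbf e$ pulls back, so $x^{\alpha_0}$ lies in the formal ideal generated by $x^{\alpha_1},\ldots,x^{\alpha_k}$. It is therefore divisible by one of these monomials, and
\[
|f_0\circ\pi|\leq C\sum_{i\geq1}|f_i\circ\pi|
\]
near the point. Since $\pi$ is proper and surjective, finitely many such estimates give \eqref{fg} near $\mathbf e$. Proposition~\ref{FG} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}(iii)]
Finite type means that at each unit vector tangent to $\Sigma$ we have $\G^dy\neq0$ for some $d\geq2$. Then \eqref{fg} holds near that vector, and Proposition~\ref{FG} gives \eqref{logfree}. By compactness, the condition involves finitely many derivatives and is open.

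For density, write $\Sigma$ locally as a graph $y=\Psi(x)$, $x\in\R^{n-2}$, and add to $\Psi$ a small $\R^2$-valued polynomial $p$ of degree at most $n-1$. For a point $x$ and a Euclidean unit vector $\mathbf e\in\R^{n-2}$, let $(x(u),y(u))$ be the geodesic tangent to the new graph with $x(0)=x$ and $x'(0)=\mathbf e$. Infinite order contact requires
\[
\partial_u^j\big[y(u)-(\Psi+p)(x(u))\big]_{u=0}=0,\qquad2\leq j\leq n-1.
\]
The $j$th expression is $-\partial_{\mathbf e}^jp(x)$ plus a smooth function of $x$, $\mathbf e$ and the lower derivatives of $p$ at $x$. So these $2n-4$ scalar equations define a submanifold of codimension $2n-4$ in the variables $(x,\mathbf e,p)$. As $(x,\mathbf e)$ has dimension $2n-5$, its projection to the space of $p$ has measure zero. Multiplying $p$ by a cutoff, we achieve finite type over a given compact coordinate patch by an arbitrarily small perturbation. By openness, finitely many such steps suffice.
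\end{proof}

\section{Proof of Theorem 2}\label{sec:lower}

\subsection{Logarithmic growth in the plane}

For $N=2^J$, let
\[
q_N(\sigma)=\varepsilon_0\sum_{j=1}^J2^{-j/2}\cos(2\pi2^j\sigma).
\]
Splitting the sum at $2^j|\sigma-\sigma'|=1$ shows that, for a small absolute $\varepsilon_0>0$,
\begin{equation}\label{profile}
|q_N(\sigma)-q_N(\sigma')|^2\leq|\sigma-\sigma'|,\qquad|q_N^{(i)}|\leq C(2\pi N)^i\quad(i\geq0).
\end{equation}
The next lemma is a form of the example in \cite{MS}, with the profiles of \cite[Lemma~3.2]{WZ}. We include the proof because we need bounds on the initial data.

\begin{lemma}\label{plane}
For large $N$ there is $\psi_0\in\mathcal S(\R^2)$ with $\norm{\psi_0}_2\leq1$, each of whose Schwartz seminorms is bounded by a fixed power of $N$, such that $\psi(\sigma,\cdot)=e^{i\sigma\Delta/2}\psi_0$ satisfies
\[
\int_0^1|\psi(\sigma,(q_N(\sigma),0))|^2\dd\sigma\geq c\log N.
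\]
\end{lemma}

\begin{proof}
Put
\[
\Xi(\eta)=\int_0^1e^{i\sigma|\eta|^2/2-i\eta_1q_N(\sigma)}\dd\sigma,\qquad
\mathcal J=\int_{\R^2}e^{-|\eta|^2/(2N)}|\Xi(\eta)|^2\dd\eta.
\]
With $h=\sigma-\sigma'$, $x=q_N(\sigma)-q_N(\sigma')$ and $\alpha=N^{-1}-ih$, the Gaussian integral gives
\[
\mathcal J=2\pi\iint_{[0,1]^2}\operatorname{Re}\big(\alpha^{-1}e^{-x^2/(2\alpha)}\big)\dd\sigma\dd\sigma'.
\]
The region $|h|\leq1/N$ contributes $O(1)$. Elsewhere $x^2\leq|h|$ shows that the integrand is
\[
\frac{\sin(x^2/(2h))}h+O\Big(\frac1{Nh^2}\Big)\geq\frac{x^2}{4h^2}-\frac C{Nh^2}.
\]
By orthogonality,
\[
\int_0^{1/2}|q_N(\sigma+h)-q_N(\sigma)|^2\dd\sigma=\varepsilon_0^2\sum_{j=1}^J2^{-j}\sin^2(\pi2^jh).
\]
For $2\leq j\leq J$, the integral of the $j$th term against $h^{-2}\dd h$ over $[2^{-j},2^{1-j}]$ is a positive constant. Thus $\mathcal J\geq c\log N-C$.

Define $\psi_0$ by $\widehat{\psi_0}=\mathcal J^{-1/2}e^{-|\eta|^2/(2N)}\Xi$, with the unitary Fourier transform. Then $\norm{\psi_0}_2\leq1$. The seminorm bounds hold because $|\partial^\alpha\Xi|\leq C_\alpha(1+|\eta|)^{|\alpha|}$. Finally,
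\[
\int_0^1\psi(\sigma,(q_N(\sigma),0))\dd\sigma=\frac1{2\pi}\int\widehat{\psi_0}\,\overline\Xi\dd\eta=\frac{\mathcal J^{1/2}}{2\pi},
\]
and Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{A local lower bound}

Write
\[
\Lambda^*_\Sigma(\lambda)=1+\sup_{\mu\leq\lambda^2}\Lambda_\Sigma(\mu),\qquad
\norm f_\lambda^2=\norm f_{L^2(M)}^2+\lambda^{-2}\norm{\nabla f}_{L^2(M)}^2.
\]

\begin{lemma}\label{spacetime}
If $\lambda\geq2$, $0<r\leq1$, and $U$ is smooth on $[0,r]\times M$, then
\[
\norm U_{L^2([0,r]\times\Sigma)}\leq C\big(\lambda\Lambda_\Sigma^*(\lambda)\big)^{1/2}
\Big(\norm{U(0)}_\lambda+\int_0^r\norm{\Big(i\partial_T+\frac{\Delta_g}{2\lambda}\Big)U(T)}_\lambda dT\Big).
\]
\end{lemma}

\begin{proof}
By Duhamel's formula and Minkowski's inequality, it suffices to treat $U(T)=e^{iT\Delta_g/(2\lambda)}f$ on $[0,1]$. Let $\mu_j=\sqrt{2\lambda j}$, and let $f_j$ and $U_j$ be the parts of $f$ and $U$ with spectrum in $[\mu_j,\mu_{j+1})$. Choose $\phi\in\mathcal S(\R)$ with $|\phi|\geq1$ on $[0,1]$ and $\widehat\phi$ compactly supported. The Fourier transforms in $T$ of the functions $\phi U_j$ have boundedly overlapping supports. Hence
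\[
\norm U_{L^2([0,1]\times\Sigma)}^2\leq C\sum_j\sup_T\norm{U_j(T)}_{L^2(\Sigma)}^2.
\]
The interval $[\mu_j,\mu_{j+1})$ is covered by at most $1+2\lambda/\mu_{j+1}$ unit intervals, so
\[
\norm{U_j(T)}_{L^2(\Sigma)}^2\leq C(\lambda+\mu_{j+1})\sup_{\mu\leq\mu_{j+1}}\Lambda_\Sigma(\mu)\norm{f_j}_2^2.
\]
The supremum is at most $C\Lambda_\Sigma^*(\lambda)(1+\mu_{j+1}/\lambda)$, where we use \eqref{bgt} if $\mu_{j+1}>\lambda^2$. The right side is therefore at most $C\lambda\Lambda_\Sigma^*(\lambda)\norm{f_j}_\lambda^2$. Sum in $j$.
\end{proof}

Let $(t,X)\in\R\times\R^{n-1}$ be Fermi coordinates along a geodesic segment $\{X=0\}$, so that $g^{ij}=\delta^{ij}+O(|X|^2)$. Suppose that near the origin $\Sigma$ is parametrized by
\begin{equation}\label{param}
(t,z)\longmapsto(t,\Psi(t,z)),\qquad z\in\R^{n-3},\quad\partial_z\Psi\text{ injective}.
\end{equation}

\begin{proposition}\label{local}
There is $\beta=\beta(n)>0$ with the following property. Let $N$ be a large power of two, $r=N^{-2\beta}$, $\lambda\geq r^{-2}$, and $\epsilon=(r/\lambda)^{1/2}$. Suppose that, for some small $t_0$ and some unit vector $\nu$ orthogonal to the range of $\partial_z\Psi(t_0,0)$,
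\begin{equation}\label{arc}
\Psi(t_0+r\sigma,0)=\epsilon\,q_N(\sigma)\nu,\qquad0\leq\sigma\leq1.
\end{equation}
Then $\Lambda_\Sigma^*(\lambda)\geq c\log N$. The constant $c$ and the lower threshold for $N$ depend only on $(M,g,\Sigma)$ and the parametrization.
\end{proposition}

\begin{proof}
Translate $t_0$ to $0$. Rotate $X=(X',X'')\in\R^{n-3}\times\R^2$ so that the range of $\partial_z\Psi(0,0)$ is $\{X''=0\}$ and $\nu$ is the first basis vector of $\R^2$. Let $\Gamma(\sigma,\cdot)=e^{i\sigma\Delta/2}e^{-|X'|^2}$, and put $\Phi(\sigma,X)=\Gamma(\sigma,X')\psi(\sigma,X'')$ with $\psi$ from Lemma~\ref{plane}. Then $i\Phi_\sigma+\frac12\Delta\Phi=0$. For $|\sigma|\leq3$, the $L^2$ norm of $\Phi(\sigma,\cdot)$ is bounded, and each weighted norm of each derivative of $\Phi$ is bounded by a power of $N$. Only finitely many of these norms occur below, and we choose $\beta$ so that they are all $O(N^\beta)$.

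Take $\theta\in C_c^\infty((-2,2))$ equal to one on $[-1,1]$, and a fixed cutoff $\chi(X)$ equal to one near $0$. For $0\leq T\leq r$ define
\[
U(T,t,X)=r^{-1/2}\epsilon^{-(n-1)/2}e^{i\lambda(t-T/2)}\,
\theta\Big(\frac{t-T}r\Big)\chi(X)\,\Phi\Big(\frac tr,\frac X\epsilon\Big).
\]
Since $(\lambda\epsilon)^{-1}=(\lambda r)^{-1/2}\leq r^{1/2}=N^{-\beta}$, we have $\norm{U(0)}_\lambda\leq C$.

Apply $i\partial_T+\Delta_g/(2\lambda)$ to $U$. For the Euclidean Laplacian, the terms of order $\lambda$ cancel, as do the two terms containing $r^{-1}\theta'$. Because $\lambda\epsilon^2=r$, the other terms of order $r^{-1}$ combine to a multiple of $i\Phi_\sigma+\frac12\Delta\Phi=0$. The remaining terms have coefficients $O((\lambda r^2)^{-1})$ or $O((\lambda\epsilon)^{-1})$, which are bounded. The difference between $\Delta_g$ and the Euclidean Laplacian has second-order coefficients $O(|X|^2)$ and bounded first-order coefficients. It contributes terms of size $\lambda\epsilon^2+1\leq2$, with weights in $X/\epsilon$. A further derivative costs at most a factor $\lambda$. Thus
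\[
\int_0^r\norm{\Big(i\partial_T+\frac{\Delta_g}{2\lambda}\Big)U(T)}_\lambda dT\leq CrN^\beta\leq C.
\]

Now let $t=r\sigma$ with $0\leq\sigma\leq1$, and let $|z|\leq\epsilon$. Both cutoffs equal one at the corresponding point of $\Sigma$. By \eqref{arc} and $\epsilon\leq r$,
\[
\epsilon^{-1}\Psi(t,z)=q_N(\sigma)\nu+\epsilon^{-1}\partial_z\Psi(0,0)z+O(r).
\]
Since $|\Gamma|$ is bounded below on compact sets,
\[
|\Phi(\sigma,\epsilon^{-1}\Psi(t,z))|\geq c|\psi(\sigma,(q_N(\sigma),0))|-CrN^\beta.
\]
Integrating in $T$, $t$ and $z$, we obtain from Lemma~\ref{plane}
\[
\norm U_{L^2([0,r]\times\Sigma)}^2\geq c\,r^{-1}\epsilon^{-(n-1)}\cdot r^2\epsilon^{n-3}\log N=c\lambda\log N.
\]
Compare this with Lemma~\ref{spacetime}.
\end{proof}

\subsection{A fixed submanifold}

Both constructions start from a closed submanifold $\Sigma_0$ containing a geodesic segment. Parametrize it as in \eqref{param} by $\Psi_0$, with $\Psi_0(t,0)=0$ for small $t$. Choose points $t_j\to0$, disjoint small open intervals $I_j\ni t_j$, cutoffs $\chi_j\in C_c^\infty(I_j)$ equal to one near $t_j$, and a cutoff $\chi(z)$ equal to one near $0$. Let $\nu_j$ be a unit vector orthogonal to the range of $\partial_z\Psi_0(t_j,0)$.

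Given large numbers $\lambda_j$ and $R_j\leq\lambda_j^{1/2}$, let $N_j$ be the largest power of two with $2\pi N_j^{1+2\beta}\leq R_j$, and put $r_j=N_j^{-2\beta}$. Then $\log N_j\approx\log R_j$ and $\lambda_j\geq r_j^{-2}$. Define
\begin{equation}\label{glue}
\Psi(t,z)=\Psi_0(t,z)+\chi(z)\sum_j\chi_j(t)x_j(t)\nu_j,\qquad
x_j(t)=\Big(\frac{r_j}{\lambda_j}\Big)^{1/2}q_{N_j}\Big(\frac{t-t_j}{r_j}\Big).
\end{equation}
By \eqref{profile},
\begin{equation}\label{xj}
|x_j^{(i)}|\leq C\lambda_j^{-1/2}R_j^i,\qquad i\geq0.
\end{equation}
If the series in \eqref{glue} converges in $C^\infty$ and is small in $C^1$, it defines a closed embedded submanifold $\Sigma'$ equal to $\Sigma_0$ outside the patch. If each $R_j$ is large enough that $\chi_j=1$ on $[t_j,t_j+r_j]$, then \eqref{arc} holds at $t_j$. Provided that $R_j\to\infty$, Proposition~\ref{local} gives
\begin{equation}\label{star}
\Lambda_{\Sigma'}^*(\lambda_j)\geq c\log R_j\qquad\text{for all large }j.
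\end{equation}

\begin{proof}[Proof of Theorem~\ref{lower}(i)]
The sequence $a_i=W_i/W_{i+1}$ is decreasing and summable. Apply the infinite convolution construction of \cite[Theorem~1.3.5]{Hor} to $\min\{a_i,\varepsilon\}$ with $\varepsilon$ small, and convolve with the indicator function of an interval. This gives cutoffs in $\Cw$ with arbitrarily small supports. In particular we can arrange
\[
|\chi_j^{(i)}|\leq C_j2^iW_i,\qquad i\geq0,
\]
and $\chi\in\Cw$.

Fermi coordinates on $M$ are real analytic. In such a chart, take a small Euclidean sphere of dimension $n-2$ tangent at the origin to the plane $\{X''=0\}$, and flatten it near the origin with a $\Cw$ cutoff. This is our $\Sigma_0$. It has $\Psi_0(t,z)=(z,0)$ near the origin, so we can take all $\nu_j$ equal.

Let $R_j=\exp(\Omega_w(\lambda_j)/4)$. By \eqref{Omega}, $R_j^i\leq(\lambda_jW_i)^{1/4}\leq\lambda_j^{1/4}W_i$ for all $i\geq0$. In particular $R_j\leq\lambda_j^{1/2}$ when $\lambda_j$ is large. Log-convexity gives $W_iW_{m-i}\leq W_m$, so \eqref{xj} and Leibniz' rule yield
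\[
|(\chi_jx_j)^{(m)}|\leq CC_j\lambda_j^{-1/4}3^mW_m,\qquad m\geq0.
\]
Since $\Omega_w(\lambda)\to\infty$, we can choose $\lambda_j$ so large that the conditions on $R_j$ hold and $\sum_jC_j\lambda_j^{-1/4}$ is as small as we wish. Then $\Sigma'$ is of class $\Cw$.

The function $\Omega_w$ is nondecreasing and $\Omega_w(\lambda^2)\leq2\Omega_w(\lambda)$. By \eqref{star}, for large $j$ there are $\mu_j\leq\lambda_j^2$ with $\Lambda_{\Sigma'}(\mu_j)\geq c\,\Omega_w(\lambda_j^2)$. These tend to infinity because $\Lambda_{\Sigma'}$ is locally bounded. Hence $\Lambda_{\Sigma'}(\mu_j)\geq c\,\Omega_w(\mu_j)$, and the upper limit is positive. It is finite by Theorem~\ref{upper}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}(ii)]
Take Fermi coordinates along a geodesic having infinite order contact with $\Sigma$ at $t=0$. After a rotation, $\Sigma$ is locally a graph $X''=\varphi(t,X')$, and $\varphi(t,0)$ vanishes to infinite order at $t=0$. If $\theta$ is a cutoff equal to one near $0$, then $\theta(t/\varepsilon)\chi(X')\varphi(t,0)$ tends to zero in $C^\infty$ as $\varepsilon\to0$. Subtracting it from $\varphi$ gives a submanifold $\Sigma_0$, as close to $\Sigma$ as we wish, which contains a geodesic segment.

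Let $R_j=\lambda_j^{1/(4j)}$. By \eqref{xj}, $\norm{\chi_jx_j}_{C^j}\leq C_j\lambda_j^{-1/4}$. Fix $\mu_0\geq2$ such that $L(\mu)\leq\log\mu$ for $\mu\geq\mu_0$. Since $L=o(\log\lambda)$, we can choose $\lambda_j$ so large that the conditions on $R_j$ hold and
\[
\norm{\chi_jx_j}_{C^j}\leq2^{-j},\qquad
1+\sup_{\mu_0\leq\mu\leq\lambda_j^2}L(\mu)\leq j^{-2}\log\lambda_j.
\]
The series in \eqref{glue} then converges in $C^\infty$. Omitting finitely many terms, we place $\Sigma'$ in the prescribed neighborhood of $\Sigma$. By \eqref{star}, for large $j$ there are $\mu_j\leq\lambda_j^2$ with
\[
\Lambda_{\Sigma'}(\mu_j)\geq cj^{-1}\log\lambda_j\geq cj.
\]
So $\mu_j\to\infty$, and $\Lambda_{\Sigma'}(\mu_j)\geq cjL(\mu_j)$ for large $j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Resolution of singularities in Denjoy--Carleman classes}, Selecta Math. (N.S.) \textbf{10} (2004), 1--28. arXiv:math/0108204.

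\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds}, Duke Math. J. \textbf{138} (2007), 445--486.

\bibitem{CS} X. Chen and C. D. Sogge, \emph{A few endpoint geodesic restriction estimates for eigenfunctions}, Comm. Math. Phys. \textbf{329} (2014), 435--459.

\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, second edition, Springer, Berlin, 1990.

\bibitem{Hu} R. Hu, \emph{$L^p$ norm estimates of eigenfunctions restricted to submanifolds}, Forum Math. \textbf{21} (2009), 1021--1052.

\bibitem{MS} S. J. Montgomery-Smith, \emph{Time decay for the bounded mean oscillation of solutions of the Schr\"odinger and wave equations}, Duke Math. J. \textbf{91} (1998), 393--408.

\bibitem{PP} M. Papadimitrakis and I. R. Parissis, \emph{Singular oscillatory integrals on $\R^n$}, arXiv:0707.2757.

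\bibitem{Par} I. R. Parissis, \emph{A sharp bound for the Stein--Wainger oscillatory integral}, Proc. Amer. Math. Soc. \textbf{136} (2008), 963--972.

\bibitem{RS} F. Ricci and E. M. Stein, \emph{Harmonic analysis on nilpotent groups and singular integrals I. Oscillatory integrals}, J. Funct. Anal. \textbf{73} (1987), 179--194.

\bibitem{SS} E. M. Stein and B. Street, \emph{Multi-parameter singular Radon transforms III: real analytic surfaces}, Adv. Math. \textbf{229} (2012), 2210--2238.

\bibitem{Tat} D. Tataru, \emph{Phase space transforms and microlocal analysis}, in Phase space analysis of partial differential equations, Vol. II, Scuola Norm. Sup., Pisa, 2004, 505--524.

\bibitem{WZ1} X. Wang and C. Zhang, \emph{Sharp endpoint estimates for eigenfunctions restricted to submanifolds of codimension 2}, Adv. Math. \textbf{386} (2021), 107835.

\bibitem{WZ} X. Wang and C. Zhang, \emph{Endpoint eigenfunction restriction estimates in codimension two}, arXiv:2609.18290.

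\bibitem{ZZ} C. Zhang and Z. Zhu, \emph{Maximal growth of the Stein--Wainger oscillatory integral}, arXiv:2603.23238.

\end{thebibliography}
\end{document}
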